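\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{amssymb,amsthm,amsmath,enumitem}
\usepackage[centering,top=3cm,bottom=2.5cm]{geometry}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\ee}{\mathbf e}
\newcommand{\cE}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\pr}{pr}
\setlist[enumerate]{label=\textup{(\roman*)}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
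\newcommand{\step}[2]{\par\smallskip\noindent\textbf{Step #1.} \emph{#2}\par\nopagebreak}
\numberwithin{equation}{section}

\title[Exponential mixing and the CLT]{Exponential mixing implies the central limit theorem for SRB measures, but not for measures of maximal entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{37A25, 37C40, 37D25, 37D35, 60F05}
\keywords{Exponential mixing, CLT, SRB measure, measure of maximal entropy, Pesin theory}

\begin{document}
\begin{abstract}
For each $R\geq2$, Bassols Cornudella and Castro constructed smooth systems that are exponentially mixing of order $R$, fail to be so at order $2R+2$, and violate the central limit theorem (CLT). They left open whether the CLT can fail in this way for a smooth measure or for an equilibrium state. We settle both cases. If a $\mathcal C^{1+\alpha}$ diffeomorphism has exponential decay of two-point correlations for a smooth or SRB measure, then every centred H\"older observable satisfies the CLT and the weak invariance principle, with convergence of all moments. This answers a question of Dolgopyat, Dong, Kanigowski and N\'andori. On the other hand, every closed manifold of dimension at least three carries a $\mathcal C^\infty$ diffeomorphism whose unique measure of maximal entropy is exponentially mixing of order $R$, is not exponentially mixing of order $R+1$, and violates the CLT along every subsequence. The optimal order $R+1$ is also attained in the Anosov and physical realisations.
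\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $T$ be a diffeomorphism of a closed Riemannian manifold $M$, preserving a probability measure $\mu$. For an observable $f:M\to\R$, write
\[
S_nf:=\sum_{i=0}^{n-1}f\circ T^i .
\]
When $\mu$ is ergodic and $f$ is integrable, $S_nf/n$ tends almost everywhere to $\mu(f):=\int f\,d\mu$. The central limit theorem (CLT) describes the error. A centred observable, that is, one with $\mu(f)=0$, \emph{satisfies the CLT} if $S_nf/\sqrt n$ converges in distribution under $\mu$ to a normal law, possibly degenerate.

For times $0\leq n_1<\dots<n_s$, put $\Delta(\mathbf n):=\min_i(n_{i+1}-n_i)$. The system is \emph{exponentially mixing of order $s$} if there are $C,c>0$ such that
\begin{equation}\label{eq:mixing}
\Bigl|\mu\Bigl(\prod_{i=1}^sf_i\circ T^{n_i}\Bigr)-\prod_{i=1}^s\mu(f_i)\Bigr|
\leq Ce^{-c\Delta(\mathbf n)}\prod_{i=1}^s\|f_i\|_{\mathcal C^1}
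\end{equation}
for all such times and all $f_i\in\mathcal C^1(M)$. \emph{Exponentially mixing}, with no order given, means $s=2$. By mollification, replacing the $\mathcal C^1$ norm with a Lipschitz, H\"older or $\mathcal C^r$ norm changes only the constants.

Bj\"orklund and Gorodnik~\cite{BG} deduce the CLT from exponential mixing of all orders. Bassols Cornudella and Castro~\cite{BC} showed that no finite order is enough. For each $R\geq2$ they give smooth systems that satisfy \eqref{eq:mixing} for $s=R$ but not for $s=2R+2$, and for which the CLT fails. Their measures are supported on horseshoes and can be made physical.

In this paper we determine how far this phenomenon extends. We improve $2R+2$ to the optimal value $R+1$, and we obtain the counterexample for the unique measure of maximal entropy of a $\mathcal C^\infty$ diffeomorphism (Theorem~\ref{thm:mme}). We also prove that there is no counterexample to the CLT with a smooth or SRB measure. For these measures, order two already implies the CLT (Theorem~\ref{thm:clt}).

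\subsection{Decay of correlations and the central limit theorem}
The usual proofs of the CLT use more than \eqref{eq:mixing} with $s=2$. Martingale approximation \cite{Gordin,Liverani} requires estimates in which one observable has no regularity, at least transversally to an invariant foliation. Young's method~\cite{Young} requires a tower with controlled return times. Estimates against bounded observables are also the usual source of large deviation bounds; see \cite{AF} and the references there.

Dolgopyat, Kanigowski and Rodriguez Hertz~\cite{DKRH} proved that exponential mixing alone makes a smooth measure Bernoulli, and Maldonado~\cite{Mal} extended this to SRB measures. The Bernoulli property does not imply the CLT \cite[Appendix~C]{DDKN}. Their proof uses Pesin sets, for which no rates are available, so it does not give \eqref{eq:mixing} for $s\geq3$.

We avoid higher-order rates altogether. First, two-point exponential mixing bounds \emph{all} moments of $S_nf/\sqrt n$, for any invariant measure (Theorem~\ref{thm:moments}). It then suffices to show that sums over disjoint time intervals become independent, at no particular speed. For an SRB measure this follows by comparing exponentially close unstable discs through a finite-time holonomy. That comparison is an idea of \cite{DKRH}, and we prove the version we need. Obtaining the CLT from uniform integrability and asymptotic independence is classical \cite[Section~19]{Bil}, \cite{Denker}.

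\subsection{Quantitative multiple mixing}
Mixing is now known to imply mixing of all orders~\cite{OpenAI}. The following quantitative questions appear as Questions~1.2 and~1.3 in~\cite{BC}. The two parts of the first come from \cite{DKRH} and \cite[Appendix~C]{DDKN}, respectively.

\begin{question}\label{q:smooth}
Let $(T,\mu)$ be exponentially mixing, with $\mu$ smooth. (i) Is it exponentially mixing of all orders? (ii) Do centred smooth observables satisfy the CLT?
\end{question}

\begin{question}\label{q:equilibrium}
What are the answers to (i) and (ii) when $\mu$ is instead an equilibrium state of a H\"older potential?
\end{question}

Theorem~\ref{thm:clt} answers Question~\ref{q:smooth}(ii) positively. Theorem~\ref{thm:mme} answers both parts of Question~\ref{q:equilibrium} negatively, already for the zero potential. Its restriction to dimension at least three is necessary. On surfaces, Buzzi, Crovisier and Sarig~\cite{BCS} prove the CLT for ergodic measures of maximal entropy of $\mathcal C^\infty$ diffeomorphisms with positive entropy.

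We do not settle Question~\ref{q:smooth}(i), and we obtain no rate of convergence in Theorem~\ref{thm:clt}.

\subsection{Stationary processes without a CLT}
Bradley and Pruss~\cite{BP09} built stationary processes with any finite order of independence and no CLT, by coupling large blocks at a sequence of scales. The construction in \cite{BC} adds finite dependence at each scale, which yields exponential mixing. We keep this hierarchical scheme, together with a complex version of the biasing lemma \cite[Lemma~5.2]{BC}.

Two features are new. We couple $R+1$ \emph{separated} blocks by a constraint modulo $R+1$, which gives the optimal order. We also attach exactly one constraint to every site, so that all placements of the blocks cost the same entropy. This makes the process the measure of maximal entropy of a subshift.

\subsection{Organisation of the paper}
Part~1 contains the dynamical results, which are stated in Section~\ref{sec:main}. Section~\ref{sec:clt} proves Theorem~\ref{thm:clt} from the moment bound, Theorem~\ref{thm:moments}. Section~\ref{sec:realisation} proves Theorem~\ref{thm:mme} from a symbolic statement, Theorem~\ref{thm:symbolic}. Part~2 is probabilistic and does not use Part~1. It proves Theorem~\ref{thm:moments} in Section~\ref{sec:moments} and Theorem~\ref{thm:symbolic} in Sections~\ref{sec:cells}--\ref{sec:entropy}.

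\part{Dynamical results}

\section{Main results}\label{sec:main}

Manifolds are nonempty, closed and of positive dimension. Gaussian laws include point masses.

\subsection{The CLT for smooth and SRB measures}
An ergodic measure of a $\mathcal C^{1+\alpha}$ diffeomorphism is an \emph{SRB measure} if it has a positive Lyapunov exponent and its conditional measures on unstable manifolds are absolutely continuous with respect to leaf volume. Zero exponents are allowed.

\begin{maintheorem}[CLT for smooth and SRB measures]\label{thm:clt}
Let $T:M\to M$ be a $\mathcal C^{1+\alpha}$ diffeomorphism, $0<\alpha\leq1$. Let $\mu$ be an invariant probability measure that is absolutely continuous or SRB, and suppose that $(T,\mu)$ is exponentially mixing. For a centred H\"older observable $f$, set
\[
\sigma_f^2:=\mu(f^2)+2\sum_{i\geq1}\mu(f\cdot f\circ T^i).
\]
Then the following hold under $\mu$.
\begin{enumerate}
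\item $S_nf/\sqrt n$ converges in distribution to $\mathcal N(0,\sigma_f^2)$.
\item The polygonal paths $W_n$ with $W_n(j/n)=S_jf/\sqrt n$ converge in distribution in $\mathcal C[0,1]$ to $\sigma_f$ times a standard Brownian motion.
\item Every moment of $S_nf/\sqrt n$ converges to the corresponding moment of $\mathcal N(0,\sigma_f^2)$.
\end{enumerate}
\end{maintheorem}

In particular, the physical measures in the counterexamples of \cite{BC} cannot be replaced by SRB measures.

\subsection{Counterexamples of optimal order}

\begin{maintheorem}[Realisation with a measure of maximal entropy]\label{thm:mme}
Let $\dim M\geq3$ and $R\geq2$. There is a $\mathcal C^\infty$ diffeomorphism $T:M\to M$ of positive entropy with a unique measure of maximal entropy $\mu$, and a centred $f_0\in\mathcal C^\infty(M)$, with the following properties.
\begin{enumerate}
\item $(T,\mu)$ is exponentially mixing of order $R$.
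\item No subsequence of $S_nf_0/\sqrt n$ converges in distribution to a Gaussian law.
\item There is $c>0$ such that, for every large $n$, some times $0\leq n_1<\dots<n_{R+1}<n$ satisfy
\[
\Delta(\mathbf n)\geq cn\quad\text{and}\quad
\mu\Bigl(\prod_{i=1}^{R+1}f_0\circ T^{n_i}\Bigr)\geq cn^{-(R+1)/2}.
\]
Hence $(T,\mu)$ is not exponentially mixing of order $R+1$.
\end{enumerate}
\end{maintheorem}

The same process sharpens both realisations of \cite{BC}.

\begin{corollary}\label{cor:physical}
For every $R\geq2$, properties \textup{(i)--(iii)} of Theorem~\ref{thm:mme} also hold, with a centred smooth observable,
\begin{enumerate}[label=\textup{(\alph*)}]
\item for some invariant measure of a fixed linear Anosov diffeomorphism of $\mathbb T^2$;
\item for a physical measure of some $\mathcal C^\infty$ diffeomorphism of any given closed surface.
\end{enumerate}
\end{corollary}

\section{The central limit theorem under Theorem~\ref{thm:moments}}\label{sec:clt}

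\subsection{Moments of Birkhoff sums}
The following result needs no smoothness. We write $\|f\|_{\Lip}:=\|f\|_\infty+\Lip(f)$.

\begin{maintheorem}\label{thm:moments}
Let $T$ be a Lipschitz map of a compact metric space, preserving a probability measure $\mu$. Suppose that there are $C,c>0$ with
\begin{equation}\label{eq:two}
|\mu(f\cdot g\circ T^n)-\mu(f)\mu(g)|\leq Ce^{-cn}\|f\|_{\Lip}\|g\|_{\Lip}
\end{equation}
for all Lipschitz $f,g$ and all $n\geq1$. Then $\sup_n\|S_nf/\sqrt n\|_{L^p(\mu)}<\infty$ for every centred Lipschitz $f$ and every $p<\infty$.
\end{maintheorem}

On a manifold, the theorem applies to $\beta$-H\"older observables if we use the metric $d^\beta$.

\subsection{Averages over unstable discs}
For the rest of this section, $(T,\mu)$ is as in Theorem~\ref{thm:clt}. It is mixing, hence ergodic. If $\mu$ is absolutely continuous, then it has a positive exponent by \cite[Proposition~1.3]{DKRH}, and it is SRB by the absolute continuity theorem \cite{PS,BaP}. We may therefore assume that $\mu$ is SRB.

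Let $E^u$ be the sum of the Oseledets spaces with positive exponent, $u$ its dimension, and $E^{cs}$ the sum of the others. Let $\lambda$ be half the smallest positive exponent. We write vectors of $\R^{\dim M}=\R^u\times\R^{cs}$ as $v=(a,b)$, with $|v|:=\max\{|a|,|b|\}$. We use two standard facts of Pesin theory \cite[Chapters~5 and~7]{BaP}, valid almost everywhere.

\begin{enumerate}[label=\textup{(P\arabic*)}]
\item For every $\eps>0$ there are a measurable function $\ell\geq1$, with $\ell(T^{\pm1}x)\leq e^\eps\ell(x)$, and a measurable family of linear isomorphisms $C_x:\R^u\times\R^{cs}\to T_xM$ taking the two factors to $E^u(x)$ and $E^{cs}(x)$, with $\|C_x^{\pm1}\|\leq\ell(x)$. With $\Phi_x:=\exp_x\circ C_x$, the map $\widehat T_x:=\Phi_{Tx}^{-1}\circ T\circ\Phi_x$ is defined for $|v|\leq1/\ell(x)$ and satisfies
\[
D\widehat T_x(0)=\operatorname{diag}(A_x,B_x),\quad\|A_x^{-1}\|\leq e^{-\lambda},\quad\|B_x\|\leq e^\eps,\quad
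\|D\widehat T_x(v)-D\widehat T_x(0)\|\leq\ell(x)|v|^\alpha .
\]
\item The unstable manifold $W^u(x)$ is an injectively immersed $\mathcal C^1$ manifold, tangent to $E^u(x)$ at $x$, whose local piece depends measurably on $x$. Let $d^u$ be its intrinsic distance and $D_r(x)$ the $d^u$-ball of radius $r$ about $x$. There is $\ell'(x)<\infty$ such that
\[
d(T^{-j}x,T^{-j}y)\leq\ell'(x)e^{-\lambda j}d^u(x,y)\quad\text{for all }j\geq0\text{ and }y\in D_{1/\ell'(x)}(x).
\]
\end{enumerate}

Let $\vol$ denote leaf volume and put $V_r(x):=\vol D_r(x)$. For a Borel function $F:M\to[0,1]$, define
\[
\cE_rF(x):=\frac1{V_r(x)}\int_{D_r(x)}F\,d\vol,
\]
with the value zero if $V_r(x)=\infty$. The SRB property enters only through the next lemma.

\begin{lemma}\label{lem:symmetry}
As $r\to0$, we have $\mu(G\,\cE_rF)-\mu(F\,\cE_rG)\to0$, uniformly over Borel functions $F,G:M\to[0,1]$.
\end{lemma}
\begin{proof}
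Take a measurable partition subordinate to the unstable manifolds. Let $\varrho_z$ be the density of the conditional measure on the atom of $z$, extended by zero to $W^u(z)$. Then
\[
\mu(G\,\cE_rF)=\int\!\!\iint_{d^u(x,y)<r}G(x)F(y)\,\frac{\varrho_z(x)}{V_r(x)}\,d\vol(y)\,d\vol(x)\,d\mu(z).
\]
Replace the fraction by $\min\{\varrho_z(x)/V_r(x),\varrho_z(y)/V_r(y)\}$. This gives a symmetric form $Q_r(F,G)$ with
\[
0\leq\mu(G\,\cE_rF)-Q_r(F,G)\leq1-Q_r(1,1).
\]
For fixed $x$, the ratio $V_r(y)/V_r(x)$ tends to one uniformly in $y\in D_r(x)$. The inner integral in $Q_r(1,1)$ is at most $\varrho_z(x)$, and it therefore tends to $\varrho_z(x)$ at every Lebesgue point $x$. Dominated convergence gives $Q_r(1,1)\to1$.
\end{proof}

\subsection{Comparison of nearby unstable discs}

\begin{definition}
Let $F_n,G_n:M\to[0,1]$ be continuous. The sequence $(F_n)$ is \emph{forward stable} if, for every $\gamma>0$,
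\[
\sup\{|F_n(x)-F_n(y)|:\ d(T^jx,T^jy)\leq e^{-\gamma n}\text{ for }0\leq j\leq n\}\longrightarrow0 .
\]
The sequence $(G_n)$ is \emph{flat at scale $r_n$} if $\sup_{y\in D_{r_n}(x)}|G_n(y)-G_n(x)|\to0$ for almost every $x$.
\end{definition}

\begin{lemma}\label{lem:holonomy}
Let $(F_n)$ be forward stable, let $\gamma,\kappa>0$, and put $r=r_n:=e^{-\gamma n}$. There is a compact set $K$ with $\mu(K)>1-\kappa$ such that, writing $K_n:=K\cap T^{-n}K$,
\[
\cE_r(F_n\one_{K_n})(x)\leq\cE_rF_n(y)+o(1)
\]
uniformly over $x,y\in K$ with $d(x,y)\leq r^2$.
\end{lemma}
\begin{proof}
Use the charts of (P1) with $\eps:=\min\{1,\lambda,\alpha\gamma\}/100$. All error terms refer to $n\to\infty$ and are uniform in the points involved.

\step{1}{We choose $K$ and a smooth map $\Pi:M\to\R^u$.}
By the theorems of Lusin and Egorov, there is a compact set $K$ of measure greater than $1-\kappa$ on which $\ell$ is bounded, $x\mapsto C_x$ is continuous, and the unstable manifolds are uniformly $\mathcal C^1$. The last condition means that a neighbourhood of $x$ in $W^u(x)$ is the $\Phi_x$-image of the graph of a function $g_x$ on a fixed ball of $\R^u$, where $g_x(0)=0$ and $Dg_x(a)\to0$ as $a\to0$, uniformly in $x\in K$.

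After discarding a little more measure, $K$ is a finite disjoint union of compact sets of small diameter. In each of them pick a point $p$, and put $\Pi:=\pr_u\circ\Phi_p^{-1}$ near that set, where $\pr_u(a,b):=a$. Extend $\Pi$ smoothly to $M$. For $z\in K$, set $\Pi_z:=\Pi\circ\Phi_z-\Pi(z)$. If the diameters are small enough, then
\begin{equation}\label{eq:Pi}
\|D\Pi_z-\pr_u\|\leq\tfrac12
\end{equation}
on a ball about $0$ that does not depend on $z\in K$.

\step{2}{Let $x,y\in K$ and $d(x,y)\leq r^2$. For some $r'=(1+o(1))r$, there is an injection $w\mapsto w'$ from $D_r(x)\cap K_n$ to $D_{r'}(y)$ such that}
\begin{equation}\label{eq:shadow}
\Pi(T^nw')=\Pi(T^nw)\quad\text{and}\quad d(T^jw,T^jw')\leq r^{1/2}\quad(0\leq j\leq n).
\end{equation}
Fix $w\in D_r(x)\cap K_n$. In the chart $\Phi_w$, the local unstable manifolds of $x$ and $y$ are graphs over $\{|a|\leq r^{3/4}\}$ of functions with derivative $o(1)$. This follows from the uniformity in Step~1. The first graph passes through $0$ and through $\Phi_w^{-1}x=O(r)$. Since $d(x,y)\leq r^2$, the function $g$ defining the second satisfies $|g(0)|=o(r)$.

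Write $\widehat T_{T^jw}=\operatorname{diag}(A_j,B_j)+(N_j^u,N_j^{cs})$. For $0\leq j\leq n$ we have $\ell(T^jw)=O(e^{\eps n})$. For large $n$, the nonlinear part is therefore defined on $\{|v|\leq r^{2/3}\}$, and its derivative there has norm at most $\eta:=r^{\alpha/2}$. Let $\mathcal B$ be the set of sequences $v_j=(a_j,b_j)$, $0\leq j\leq n$, with
\[
\|v\|:=\max_je^{-2\eps j}|v_j|\leq r^{3/4}.
\]
Their terms satisfy $|v_j|\leq r^{2/3}$. Define $\Theta(v):=(a_j^*,b_j^*)_j$ by
\begin{align*}
a_j^*&:=A_j^{-1}\bigl(a_{j+1}-N_j^u(v_j)\bigr),&
b_{j+1}^*&:=B_jb_j+N_j^{cs}(v_j)\qquad(0\leq j<n),\\
a_n^*&:=a_n-\Pi_{T^nw}(v_n),&
b_0^*&:=g(a_0).
\end{align*}
For the weighted norm, these four formulas have Lipschitz constants at most
\[
e^{-\lambda}(e^{2\eps}+\eta),\qquad e^{-2\eps}(e^\eps+\eta),\qquad\tfrac12,\qquad o(1).
\]
All four are at most $e^{-\eps/2}$ for large $n$. Moreover $\|\Theta(0)\|=|g(0)|=o(r)$. Hence $\Theta$ maps $\mathcal B$ into itself and has a unique fixed point $v$, with $\|v\|=o(r)$.

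The fixed points are exactly the orbit segments in $\mathcal B$ that start on the graph of $g$ and end on the level set of $\Pi$ through $T^nw$. Put $w':=\Phi_w(v_0)$. Then $d(T^jw,T^jw')\leq e^{3\eps n}r$, which gives \eqref{eq:shadow}. Also $d(w,w')=o(r)$, so $d(y,w')\leq(1+o(1))r$. The graph of $g$ has slope $o(1)$, so the same bound holds for $d^u(y,w')$.

Suppose that $w_1'=w_2'$. Then $\Pi(T^nw_1)=\Pi(T^nw_2)$, and the orbit of $w_2$ has coordinates $O(e^{4\eps n}r)$ in the charts along the orbit of $w_1$. These coordinates form a fixed point in $\mathcal B$ of the map $\Theta$ associated with $w=w_1$ and $y=x$. So does the zero sequence. Thus $w_1=w_2$.

\step{3}{Let $J$ be the Jacobian of $\Pi\circ T^n$ along the two leaves. Then $J(w)>0$ and $J(w')=(1+o(1))J(w)$.}
In the $j$-th chart, write the tangent plane to $T^jW^u(y)$ at $T^jw'$ as the graph of a linear map $P_j:\R^u\to\R^{cs}$. We have $\|P_0\|=o(1)$. As long as $\|P_j\|\leq1$, the derivative at $v_j$ sends $(a,P_ja)$ to
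\[
\bigl((A_j+E_j)a,\ (B_jP_j+E_j')a\bigr),\qquad\text{where }\|E_j\|,\|E_j'\|\leq\eta .
\]
Hence
\[
\|P_{j+1}\|\leq\frac{e^\eps\|P_j\|+\eta}{e^\lambda-\eta}\leq e^{-\lambda/2}\|P_j\|+\eta,
\]
and $\max_j\|P_j\|=o(1)$. Since $\|A_j^{-1}E_j\|\leq\eta$ and $n\eta\to0$, we also have
\[
\prod_{j<n}\det(A_j+E_j)=(1+o(1))\prod_{j<n}\det A_j .
\]
The charts at times $0$ and $n$ are based in $K$, so the chain rule gives
\[
J(w')=(1+o(1))\,\frac{\bigl|\det\bigl(D\Pi_{T^nw}(0)|_{\R^u}\bigr)\bigr|}{\operatorname{Jac}(C_w|_{\R^u})}\prod_{j<n}|\det A_j| .
\]
The main term is positive by \eqref{eq:Pi} and does not depend on $y$. Taking $y=x$, in which case $w'=w$, gives the same formula for $J(w)$.

\step{4}{We compare the integrals.}
The area formula gives
\[
\int_{D_r(x)\cap K_n}F_n\,d\vol=\int_{\R^u}\ \sum_{\substack{w\in D_r(x)\cap K_n\\ \Pi(T^nw)=s}}\frac{F_n(w)}{J(w)}\,ds .
\]
By \eqref{eq:shadow} and forward stability, $F_n(w)\leq F_n(w')+o(1)$. The injection preserves $s$. By Step~3 and the area formula on $D_{r'}(y)\cap\{J>0\}$, the right side is therefore at most
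\[
(1+o(1))\int_{D_{r'}(y)}(F_n+o(1))\,d\vol .
\]
Finally, $V_r(x)$, $V_r(y)$ and $V_{r'}(y)$ are all asymptotic to the volume of a Euclidean $u$-ball of radius $r$. Dividing by this volume proves the lemma.
\end{proof}

\subsection{Asymptotic independence of the past and the future}
We first replace a forward stable sequence by Lipschitz functions whose norms grow at an arbitrarily small exponential rate.

\begin{proposition}\label{prop:smoothing}
Let $(F_n)$ be forward stable and let $\gamma>0$. There are functions $F_n^\gamma:M\to[0,1]$ with $\Lip(F_n^\gamma)\leq e^{2\gamma n}$ such that
\[
\mu(F_nG_n)-\mu(F_n^\gamma G_n)\longrightarrow0
\]
whenever $(G_n)$ is flat at scale $e^{-\gamma n}$. In particular, $\mu(F_n)-\mu(F_n^\gamma)\to0$.
\end{proposition}
\begin{proof}
With the notation of Lemma~\ref{lem:holonomy}, put
\[
F_n^\gamma(y):=\sup_{x\in K}\bigl(\cE_r(F_n\one_{K_n})(x)-r^{-2}d(x,y)\bigr)^+ .
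\]
This function is $r^{-2}$-Lipschitz, and only points with $d(x,y)\leq r^2$ contribute. On $K$ we therefore have
\[
\cE_r(F_n\one_{K_n})\leq F_n^\gamma\leq\cE_rF_n+o(1).
\]
Lemma~\ref{lem:symmetry} with $G=1$ gives $\mu(\cE_r\one_{M\setminus K_n})\leq2\kappa+o(1)$. Thus $\|F_n^\gamma-\cE_rF_n\|_{L^1}\leq3\kappa+o(1)$. Letting $\kappa$ tend to zero slowly with $n$, we may assume that this norm tends to zero. Flatness gives $\|G_n-\cE_rG_n\|_{L^1}\to0$. By Lemma~\ref{lem:symmetry},
\[
\mu(F_nG_n)=\mu(F_n\,\cE_rG_n)+o(1)=\mu(G_n\,\cE_rF_n)+o(1)=\mu(G_nF_n^\gamma)+o(1).\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:decoupling}
Let $\delta>0$, and let $m=m_n$ be integers with $m\geq\delta n$ for large $n$. Suppose that $F_n$ and $H_n:=F_n\circ T^m$ are both forward stable, and that $(G_n)$ is flat at every scale $r_n\to0$. Then $\Cov_\mu(H_n,G_n)\to0$.
\end{proposition}
\begin{proof}
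Fix an integer $k\geq2$. Choose $0<\gamma_1<\dots<\gamma_k$ with $\gamma_{i+1}=3\gamma_i$ and $4\gamma_k<c\delta$, where $c$ is the rate in \eqref{eq:two}. Proposition~\ref{prop:smoothing} provides $h_i:=H_n^{\gamma_i}$ and $\widetilde F:=F_n^{\gamma_k}$.

We claim that the $h_i$ are asymptotically uncorrelated. Let $i<j$. Since $\Lip(h_i)\leq e^{2\gamma_in}$, property (P2) shows that $h_i$ and $h_i\circ T^{-m}$ are flat at the scales $e^{-\gamma_jn}$ and $e^{-\gamma_kn}$. Using Proposition~\ref{prop:smoothing} twice, we get
\[
\mu(h_jh_i)=\mu(H_nh_i)+o(1)=\mu(F_n\cdot h_i\circ T^{-m})+o(1)=\mu(\widetilde F\cdot h_i\circ T^{-m})+o(1).
\]
By \eqref{eq:two}, the last integral is $\mu(\widetilde F)\mu(h_i)+O(e^{(4\gamma_k-c\delta)n})$. Both $\mu(\widetilde F)$ and $\mu(h_j)$ equal $\mu(F_n)+o(1)$. This proves the claim.

The average $\bar h:=k^{-1}\sum_ih_i$ thus has variance at most $1/k+o(1)$. Since $G_n$ is flat at all $k$ scales,
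\[
|\Cov_\mu(H_n,G_n)|=|\Cov_\mu(\bar h,G_n)|+o(1)\leq k^{-1/2}+o(1).
\]
As $k$ is arbitrary, the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:clt}]
Theorem~\ref{thm:moments} gives $\mu\bigl(|W_n(t)-W_n(s)|^4\bigr)\leq C|t-s|^2$. By Kolmogorov's criterion, $(W_n)$ is tight in $\mathcal C[0,1]$. Let $W$ be a limit in distribution along a subsequence. Summability of the correlations gives $\mu((S_nf)^2)/n\to\sigma_f^2$. By uniform integrability, $W(t)-W(s)$ has mean zero and variance $\sigma_f^2|t-s|$.

Fix $0\leq t_1<\dots<t_k=s<s'<t\leq1$, and Lipschitz functions $\phi:\R\to[0,1]$ and $\psi:\R^k\to[0,1]$. Put $m:=\lfloor ns'\rfloor-\lfloor ns\rfloor$ and
\[
F_n:=\phi\Bigl(\frac{S_{\lfloor nt\rfloor-\lfloor ns'\rfloor}f}{\sqrt n}\Bigr),\qquad
G_n:=\psi\Bigl(\frac{S_{\lfloor nt_1\rfloor}f}{\sqrt n},\dots,\frac{S_{\lfloor nt_k\rfloor}f}{\sqrt n}\Bigr)\circ T^{-\lfloor ns\rfloor}.
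\]
The functions $F_n$ and $F_n\circ T^m$ involve only times in $[0,n]$. Since $f$ is H\"older, they are forward stable. The function $G_n$ involves only negative times, so by (P2) it is flat at every scale tending to zero. Proposition~\ref{prop:decoupling} shows that $W(t)-W(s')$ is independent of $(W(t_1),\dots,W(t_k))$.

Letting $s'\downarrow s$, we find that $W$ has independent increments. A continuous process with independent increments and $W(0)=0$ is Gaussian, by L\'evy's theorem (see also \cite[Theorem~19.1]{Bil}). Thus $W$ is $\sigma_f$ times a Brownian motion. This proves (ii) and (i), and (iii) follows from Theorem~\ref{thm:moments}.
\end{proof}

\section{Dynamical realisations under Theorem~\ref{thm:symbolic}}\label{sec:realisation}

\subsection{The symbolic theorem}
Let $\sigma$ be the left shift on $\mathsf A^\Z$, where $\mathsf A$ is a finite alphabet. For $0<\theta<1$, put $d_\theta(x,x'):=\theta^{\min\{|i|:x_i\neq x_i'\}}$, and let $\|\cdot\|_\theta$ be the corresponding Lipschitz norm. For $J\subset\Z$, write $x[J]:=(x_j)_{j\in J}$.

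\begin{maintheorem}\label{thm:symbolic}
For every $R\geq2$ there are a subshift $X\subset\mathsf A^\Z$, an invariant measure $\nu$ on $X$, and a centred function $g:X\to\{-1,R\}$ of the zeroth coordinate, with the following properties.
\begin{enumerate}
\item $\nu$ is the unique measure of maximal entropy of $X$, and its entropy is positive.
\item There is $C_R$ such that $x[J_1],\dots,x[J_R]$ are independent whenever the intervals $J_i$ have length at most $m$ and mutual distances greater than $C_Rm$.
\item For every $\theta$, the estimate \eqref{eq:mixing} holds for $(\sigma,\nu)$ with $s=R$ and the norm $\|\cdot\|_\theta$.
\item No subsequence of $S_ng/\sqrt n$ converges in distribution to a Gaussian law.
\item There is $c>0$ such that, for every large $n$, some $0\leq n_1<\dots<n_{R+1}<n$ satisfy $\Delta(\mathbf n)\geq cn$ and $\nu(\prod_ig\circ\sigma^{n_i})\geq cn^{-(R+1)/2}$.
\end{enumerate}
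\end{maintheorem}

\subsection{Transporting the measure}
A \emph{regular coding} for $T$ is a continuous injection $\pi$ of a subshift into $M$ such that $T\circ\pi=\pi\circ\sigma$ and $\|f\circ\pi\|_\theta\leq C\|f\|_{\mathcal C^1}$ for some $\theta$ and $C$. Suppose that the subshift carries a measure and a two-valued continuous function $g$ satisfying (iii)--(v) above. The two level sets of $g$ have disjoint compact images, so $g=f_0\circ\pi$ for some smooth $f_0$. The image measure and $f_0$ then satisfy (i)--(iii) of Theorem~\ref{thm:mme}.

\begin{proof}[Proof of Theorem~\ref{thm:mme}]
Take a smooth compactly supported isotopy $(\varphi_\tau)_{0\leq\tau\leq1}$ of $\R^2$ from the identity to an iterate of Smale's horseshoe map. If the iterate is high enough, then $\varphi_1$ has a regular coding $\pi_0:\mathsf A^\Z\to\R^2$ \cite{KH}. Choose a smooth compactly supported $\beta:\R^{\dim M-2}\to[0,1]$ with $\beta(0)=1$. On $\R^2\times\R^{\dim M-2}$, put
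\[
F(a,b):=(\varphi_{\beta(b)}(a),b),\qquad\pi:=(\pi_0|_X,0),\qquad\Lambda:=\pi(X).
\]
Let $U$ be an open ball containing $\Lambda$ and the support of $F$. Choose a smooth $\psi\geq0$ whose zero set is exactly $\Lambda\cup U^c$. Let $t$ be the last coordinate, let $G$ be the time-one map of the vector field $\psi\,\partial_t$, and set $T:=F\circ G$. This map is the identity outside $U$, so a chart turns it into a $\mathcal C^\infty$ diffeomorphism of $M$.

On the invariant set $U$, the function $t$ is bounded and $t\circ T-t\geq0$, with equality only on $\Lambda$. Hence no invariant measure gives mass to $U\setminus\Lambda$. On $\Lambda$ we have $T=F$, so $\pi$ is a regular coding for $T$. Every ergodic measure of $T$ is thus either a point mass outside $U$ or the image of a measure on $X$. It follows that $\mu:=\pi_*\nu$ is the unique measure of maximal entropy. The other assertions transfer as explained above.
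\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:physical}]
Let $\nu'$ be the law of $(\operatorname{sgn}g\circ\sigma^i)_{i\in\Z}$ on $\{-1,1\}^\Z$. The function $g$ descends to this factor, which inherits (iii)--(v) and is therefore ergodic. A fixed power of the cat map has a regular coding by $\{-1,1\}^\Z$ \cite[Lemma~3.9]{BC}, which gives (a). By \cite[Proposition~3.11]{BC}, for every closed surface and every ergodic measure $\nu'$ on $\{-1,1\}^\Z$, there is a $\mathcal C^\infty$ diffeomorphism with a regular coding $\pi$ for which $\pi_*\nu'$ is physical. This gives (b).
\end{proof}

\part{Probabilistic results}

\section{Moment bounds from two-point mixing}\label{sec:moments}

A large sum comes either from one short stretch of time or from two separated stretches, and two-point mixing controls the second case. Similar dichotomies underlie the Hoffmann-J\o rgensen inequality~\cite{HJ} and the multiscale analysis of random operators~\cite{vDK}.

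\begin{proof}[Proof of Theorem~\ref{thm:moments}]
Assume that $\|f\|_{\Lip}\leq1$ and write $S_n:=S_nf$. Let $L\geq2$ be a Lipschitz constant for $T$, so that $\Lip(S_l)\leq L^l$. It suffices to prove, for arbitrarily large $p$, that some $U_p<\infty$ satisfies
\begin{equation}\label{eq:tail}
\mu(|S_n|>t\sqrt n)\leq U_pt^{-p}\quad\text{for all }n\geq1\text{ and }t>0 .
\end{equation}
For $p=2$ this follows from \eqref{eq:two} and Chebyshev's inequality. We assume \eqref{eq:tail} for some $p\geq2$ and prove it for $2p$.

Choose an integer $D\geq1$ with $cD/2\geq4\log L+1$, and put $K:=128D^2$. For $n_*\geq1$, let
\[
A:=\sup_{n\leq n_*}\ \sup_{t>0}\ t^{2p}\mu(|S_n|>t\sqrt n).
\]
This is finite because $|S_n|\leq n$. We must bound it independently of $n_*$. The terms with $t<1$, $t>\sqrt n$ or $n<4K^2$ are at most $(2K)^{2p}$. Fix $4K^2\leq n\leq n_*$ and $1\leq t\leq\sqrt n$.

Split $[0,n)$ into $K$ consecutive blocks with lengths between $n/(2K)$ and $2n/K$. Call a block \emph{large} if the sum over it exceeds $a:=t\sqrt n/(2K)\geq1$ in absolute value. If $|S_n|>t\sqrt n$, then one of the following two events occurs.

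\step{1}{All large blocks lie in a run of $D$ consecutive blocks.}
The blocks outside the run contribute at most $Ka=t\sqrt n/2$. Hence the sum over the run exceeds $t\sqrt n/2$ in absolute value. There are at most $K$ runs, each of length at most $2Dn/K$. By invariance and the definition of $A$, this case has probability at most
\[
K\,At^{-2p}(8D/K)^p\leq\tfrac12At^{-2p}.
\]

\step{2}{Two large blocks have indices differing by at least $D$.}
Let their lengths be $l$ and $l'$. Their starting times differ by at least $Dn/(2K)$. The function $\phi_l:=\min\{1,(2|S_l|/a-1)^+\}$ equals one where $|S_l|>a$. It satisfies $\|\phi_l\|_{\Lip}\leq3L^l$ and, by \eqref{eq:tail},
\[
\mu(\phi_l)\leq\mu(|S_l|>a/2)\leq U_p(4K)^pt^{-p}.
\]
Apply \eqref{eq:two} to $\phi_l$ and $\phi_{l'}$, and sum over the pairs of blocks. This case has probability at most
\[
K^2\Bigl(U_p^2(4K)^{2p}t^{-2p}+9CL^{4n/K}e^{-cDn/(2K)}\Bigr).
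\]
By the choice of $D$, the last term in the bracket is at most $9Ce^{-n/K}\leq9Ce^{-t^2/K}$. The whole expression is thus at most $C't^{-2p}$, with $C'$ independent of $n_*$.

\smallskip
We conclude that $A\leq(2K)^{2p}+A/2+C'$, which is the required bound.
\end{proof}

\section{Markers, cells and spin laws}\label{sec:cells}

\subsection*{Sketch of the construction}
An independent random environment $\omega$ selects nested intervals, called cells, at all scales. Each cell has $q:=R+1$ separated arms. The sites carry spins in $\Z_q:=\Z/q\Z$, and each arm has a phase that is correlated with the sum of its spins. In each cell we require the phases to add up to zero. A family of $R$ short windows cannot detect this constraint, but the $q$-th moment of a Birkhoff sum does.

Each cell costs entropy $\log q$, so a measure of maximal entropy would favour environments with few cells. In Section~\ref{sec:subshift} we remove this bias. Every site that does not produce a cell receives a different constraint with the same cost.

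\subsection{Markers and cells}
Intervals are intervals of integers, and $J^{+r}$ is the $r$-neighbourhood of $J$. Put
\[
\ee(a):=e^{2\pi ia/q},\qquad C_q:=2+q(q+1)^4,\qquad c_0:=\tfrac12C_q^{-1/2}.
\]
Fix an integer $N\geq\max\{20q,4^{R+1}\}$ so large that
\begin{equation}\label{eq:N}
q^3(2n)^{1/2}q^{-n/8}\leq c_0^q(2n)^{-q/2}\quad\text{for all }n\geq N .
\end{equation}

An \emph{environment} is a sequence $\omega\in\{0,\dots,N-1\}^\Z$. The \emph{level} $k(p)\in\{0,1,\dots,\infty\}$ of a site $p$ is the number of consecutive zeros of $\omega$ immediately after $p$. For $2\leq k<\infty$, put $l_k:=N^{k-1}$. A site of level $k$ is a \emph{marker} if no other site of level $k$ lies within distance $4ql_k$ of it. Sites of level $0$, $1$ or $\infty$ are not markers.

We define cells by induction on $k\geq2$. Let $p$ be a marker of level $k$. For $0\leq i<2q$, let $t_i$ be the least integer $t\geq p+il_k$ such that no cell of lower level contains both $t-1$ and $t$. The \emph{cell} of $p$ is $[t_0,t_{2q-1})$, and its level is $k$. Its \emph{arms} are $B_i:=[t_{2i-2},t_{2i-1})$ for $1\leq i\leq q$. The intervals between consecutive arms are its \emph{gaps}.

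\begin{lemma}\label{lem:geometry}
\leavevmode
\begin{enumerate}
\item The cell of a level-$k$ marker $p$ lies in $[p,p+2ql_k)$. Its arms and gaps have lengths between $l_k/2$ and $2l_k$. Cells of the same level are disjoint.
\item A cell that meets a cell of higher level is contained in one of its arms or gaps.
\item For $k\geq1$ and an interval $J$, the word $\omega[J^{+N^k}]$ determines the sites and markers of each level at most $k$ in $J$. It also determines the cells of level at most $k$ that meet $J$, with all their subcells and arms.
\item For the uniform Bernoulli measure on environments and $k\geq2$, a given site is a level-$k$ marker with probability at least $N^{-k}/2$.
\end{enumerate}
\end{lemma}
\begin{proof}
By induction, the cells of level less than $k$ are nested or disjoint, and they have length at most $2ql_{k-1}\leq l_k/10$. Hence $0\leq t_i-(p+il_k)\leq l_k/10$. With the isolation of markers, this gives (i). Item (ii) follows from the definition of the $t_i$.

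For (iii), the case $k=1$ is clear. A level-$k$ cell meeting $J$ has its marker in $J^{+2ql_k}$. Recognising that marker requires $\omega$ within a further distance $4ql_k+k+1$. The lower cells used to build it meet $J^{+4ql_k}$. By induction, everything is determined within distance $7ql_k\leq N^k$ of $J$.

For (iv), the event $\{k(p)=k\}$ has probability $(1-1/N)N^{-k}$. For two distinct sites, these events are either disjoint or independent. A union bound gives the lower bound $(1-1/N)N^{-k}(1-8q/N)\geq N^{-k}/2$.
\end{proof}

By (i) and (ii), two given sites lie in different arms of at most one cell.

\subsection{Spin laws}
Fix $\omega$. A \emph{phase} on an arm $B$ is a function $\chi_B:\Z_q^B\to\Z_q$ such that $\chi_B(z+a)=\chi_B(z)+a$ for every constant $a\in\Z_q$. Suppose for now that each arm has been given some phase. The \emph{constraint} of a cell $I$ with arms $B_1,\dots,B_q$ is
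\begin{equation}\label{eq:constraint}
\chi_I(z):=\sum_{i=1}^q\chi_{B_i}(z[B_i])=0 .
\end{equation}
Since there are $q$ arms, it is preserved when a constant is added to $z$ on $I$. For an interval $J$, let $Z_J\subset\Z_q^J$ be the set of words that satisfy the constraints of all cells contained in $J$.

For $k\geq1$, partition $\Z$ into the maximal cells among those of level at most $k$, and the remaining single sites. Let $\rho_\omega^{(k)}$ be the product of the uniform measures on the sets $Z_J$, over the members $J$ of this partition. Thus $\rho_\omega^{(1)}$ is the uniform Bernoulli measure.

Under $\rho_\omega^{(k-1)}$, the word on an arm $B$ of a level-$k$ cell is uniform on $Z_B$ and independent of all other spins. The set $Z_B$ is invariant under adding constants, so $\chi_B$ is uniform on $\Z_q$. Each constraint therefore divides the number of admissible words by exactly $q$. For a function $\phi$ of the spins in a finite set $E$, it follows that
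\begin{equation}\label{eq:density}
\rho_\omega^{(k)}(\phi)=\rho_\omega^{(k-1)}\Bigl(\phi\prod_I\sum_{r\in\Z_q}\ee(r\chi_I)\Bigr),
\end{equation}
where $I$ runs over the level-$k$ cells meeting $E$. A term containing $\ee(r\chi_I)$ with $r\neq0$ integrates to zero if some arm of $I$ misses $E$. Consequently,
\begin{equation}\label{eq:stable}
\rho_\omega^{(k)}|_E=\rho_\omega^{(k-1)}|_E\quad\text{unless $E$ meets all $q$ arms of some level-$k$ cell.}
\end{equation}
The marginals on each finite set thus stabilise, and they define a measure $\rho_\omega$ on $\Z_q^\Z$. It satisfies every constraint almost surely. Under $\rho_\omega$ and under each $\rho_\omega^{(k)}$, any $q-1$ distinct spins are independent and uniform.

\begin{lemma}\label{lem:fourth}
Let $Y:=\sum_ja_j\ee(z_j)$, with finitely many nonzero coefficients $a_j\in\mathbb C$. For every $k$ and every choice of phases, $\rho_\omega^{(k)}(|Y|)\geq2c_0\|a\|_2$.
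\end{lemma}
\begin{proof}
Pairwise independence gives $\rho_\omega^{(k)}(|Y|^2)=\|a\|_2^2$. By H\"older's inequality, it suffices to show that $\rho_\omega^{(k)}(|Y|^4)\leq C_q\|a\|_2^4$. For $k=1$, the fourth moment is at most $2\|a\|_2^4$.

Each monomial in $|Y|^4$ involves at most $4<2q$ sites, so it meets all the arms of at most one cell of a given level. By \eqref{eq:density},
\[
\rho_\omega^{(k)}(|Y|^4)-\rho_\omega^{(k-1)}(|Y|^4)=\sum_I\sum_{r\neq0}\rho_\omega^{(k-1)}\bigl(|Y|^4\ee(r\chi_I)\bigr).
\]
Fix $I$ and $r$. Write $Y=Y_0+Y_1+\dots+Y_q$, where $Y_i$ is the part on the $i$-th arm and $Y_0$ is the rest. These variables are independent and centred under $\rho_\omega^{(k-1)}$. Put $s_i:=\|a[B_i]\|_2$.

Expand $|Y|^4$ into $(q+1)^4$ products. A product contributes only if it contains each of $Y_1,\dots,Y_q$, possibly conjugated. Since $q\geq3$, it then contains $Y_0$ at most once, and it vanishes if it does contain $Y_0$. The remaining products contribute at most $s_1s_2s_3s_4$ if $q=4$, and at most $s_1s_2s_3\max_is_i$ if $q=3$. There are none if $q\geq5$. Both bounds are at most $\sum_{i<i'}s_i^2s_{i'}^2$.

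Two sites lie in different arms of at most one cell. The sum of the last expression over all cells of all levels is therefore at most $\|a\|_2^4$. This gives the constant $C_q$.
\end{proof}

\subsection{Choice of the phases}
For an arm $B$, let $\E_B$ denote the uniform average over $Z_B$. For $j\in B$ and $r\in\Z_q\setminus\{0\}$, put
\[
v_r(j,B):=\E_B\bigl[\ee\bigl(r(z_j-\chi_B(z))\bigr)\bigr].
\]
The first half of the next proof follows \cite[Lemma~5.2]{BC}.

\begin{lemma}\label{lem:phase}
Whatever the phases at lower levels, $\chi_B$ can be chosen so that, for all $j\in B$ and $r\neq0$,
\[
\bigl|v_r(j,B)-c_0|B|^{-1/2}\one_{\{r=\pm1\}}\bigr|\leq q|B|^{1/2}q^{-|B|/4}.
\]
\end{lemma}
\begin{proof}
Consider the vectors $(\E_B[\ee(z_j)\overline{\psi(z)}])_{j\in B}$, where $\psi:Z_B\to\mathbb C$ and $|\psi|\leq1/2$. They form a compact convex subset of $\mathbb C^B$. Its support function in the direction $a$ is $\frac12\E_B|\sum_j\bar a_j\ee(z_j)|$, which is at least $c_0\|a\|_2$ by Lemma~\ref{lem:fourth}. The set therefore contains the ball of radius $c_0$. In particular, some $\psi$ satisfies
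\[
\E_B[\ee(z_j)\overline{\psi(z)}]=c_0|B|^{-1/2}\quad\text{for every }j\in B .
\]
Replacing $\psi$ by $q^{-1}\sum_a\ee(-a)\psi(\cdot+a)$, we may assume that $\psi(z+a)=\ee(a)\psi(z)$.

We now choose the phase at random. Independently in each orbit $\{z+a:a\in\Z_q\}\subset Z_B$, fix a representative $z$ and set $\chi_B(z)=b$ with probability
\[
q^{-1}\bigl(1+\psi(z)\ee(-b)+\overline{\psi(z)}\ee(b)\bigr).
\]
Extend $\chi_B$ equivariantly, and define it to be $z_{\min B}$ outside $Z_B$. For $z\in Z_B$, the mean of $\ee(r\chi_B(z))$ is $\psi(z)$ if $r=1$, is $\overline{\psi(z)}$ if $r=-1$, and is zero for all other $r\neq0$. Thus $v_r(j,B)$ has mean $c_0|B|^{-1/2}\one_{\{r=\pm1\}}$. It is an average of $|Z_B|/q$ independent variables of modulus one, so its variance is at most $q/|Z_B|$.

The arm contains at most $\sum_{k\geq2}|B|/l_k\leq|B|/2$ cells, so $|Z_B|\geq q^{|B|/2}$. The sum of the variances over $j$ and $r$ is at most $q^2|B|q^{-|B|/2}$. For some outcome, the sum of the squared deviations is no larger.
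\end{proof}

From now on the phases are those of Lemma~\ref{lem:phase}, chosen by induction on the level. We make one choice for each set $Z_B$ up to translation. The construction then commutes with the shift, and the marginals of $\rho_\omega$ on finite sets are locally constant in $\omega$. Define
\[
g(a):=q\one_{\{a=0\}}-1=\sum_{r\neq0}\ee(ra)\qquad(a\in\Z_q).
\]

\begin{lemma}\label{lem:correlation}
Let $j_1<\dots<j_q$. If these sites lie one in each arm of a level-$k$ cell, then
\[
\rho_\omega\Bigl(\prod_{i=1}^qg(z_{j_i})\Bigr)\geq c_0^q(2l_k)^{-q/2}.
\]
If there is no such cell, the left side is zero.
\end{lemma}
\begin{proof}
The expectation is zero under $\rho_\omega^{(1)}$. By \eqref{eq:stable}, it can change only at the level of a cell as in the statement, and there is at most one such cell. Invariance under adding constants gives $\E_B[g(z_j)\ee(-r\chi_B)]=v_r(j,B)$. By \eqref{eq:density}, the change is
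\[
\sum_{r\neq0}\prod_{i=1}^qv_r(j_i,B_i).
\]
By Lemma~\ref{lem:phase}, this differs from $2c_0^q\prod_i|B_i|^{-1/2}\geq2c_0^q(2l_k)^{-q/2}$ by at most $q^3(2l_k)^{1/2}q^{-l_k/8}$. Now use \eqref{eq:N}.
\end{proof}

\section{The subshift and exponential mixing of order $R$}\label{sec:subshift}

\subsection{Construction of the stationary process}
Let $\mathsf A:=\{0,\dots,N-1\}\times\Z_q^3$, and write points of $\mathsf A^\Z$ as $x=(\omega,z,\xi,y)$. Every site $p$ of finite level carries one constraint. If $p$ is a marker, this is the constraint \eqref{eq:constraint} of its cell. Otherwise it is
\begin{equation}\label{eq:dummy}
y_p=L_p(\xi):=\sum_{i=1}^{2R}\xi_{p+2^iN^{k(p)}} .
\end{equation}
Let $X$ be the set of points satisfying all these constraints. For $k\geq1$, let $X^{(k)}\supset X$ be the set of points satisfying those of the sites of level at most $k$. Each constraint says that one clopen condition implies another, so these sets are subshifts.

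Define $\nu^{(k)}$ on $X^{(k)}$ as follows. Sample $\omega$ and $\xi$ from the uniform Bernoulli measures, and sample $z$ from $\rho_\omega^{(k)}$. Define $y_p$ by \eqref{eq:dummy} at the non-markers of level at most $k$, and sample the other $y_p$ uniformly. Given $\omega$, all these choices are independent. Define $\nu$ on $X$ in the same way, using $\rho_\omega$ and all finite levels. These measures are shift invariant. The observable of Theorem~\ref{thm:symbolic} is $g(x):=g(z_0)$, which is centred.

\begin{proposition}\label{prop:windows}
Let $k\geq1$.
\begin{enumerate}
\item Under $\nu^{(k)}$, the restrictions of $x$ to any family of intervals at mutual distances greater than $3\cdot4^RN^k$ are independent.
\item If $J$ is a union of at most $R$ intervals of length at most $N^k/2$, then $\nu|_J=\nu^{(k)}|_J$.
\end{enumerate}
\end{proposition}
\begin{proof}
For (i), no cell of level at most $k$ meets two of the intervals, and the sums \eqref{eq:dummy} of level at most $k$ have range at most $4^RN^k$. The restrictions are therefore independent given $\omega$. By Lemma~\ref{lem:geometry}(iii), the conditional law on an interval $J$ depends only on $\omega[J^{+N^k}]$. These words are independent, which proves (i).

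For (ii), we fix $\omega$ and compare the conditional laws. The gaps of a cell of level greater than $k$ have length at least $N^k/2$. Hence $J$ meets at most $R<q$ of its arms, and \eqref{eq:stable} gives $\rho_\omega|_J=\rho_\omega^{(k)}|_J$.

Let $P$ be the set of non-markers in $J$ of finite level greater than $k$. It remains to show that $(L_p(\xi))_{p\in P}$ is uniform and independent of $\xi[J^{+4^RN^k}]$. By duality for finite abelian groups, it suffices to prove the following. If the coefficients $c_p\in\Z_q$ are not all zero, then $\sum_{p\in P}c_pL_p$ has a nonzero coefficient outside $J^{+4^RN^k}$.

Among the sites with $c_p\neq0$, choose $p$ of maximal level $k'>k$. The form $L_p$ uses $2R$ coordinates, at mutual distances at least $2N^{k'}$. The set $J^{+4^RN^{k'-1}}$ contains $J^{+4^RN^k}$ and the supports of all the forms of lower level. It is a union of at most $R$ intervals shorter than $N^{k'}$, so it contains at most $R$ of these coordinates.

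Another form $L_{p'}$ of level $k'$ shares a coordinate with $L_p$ only if $p'-p=(2^i-2^{i'})N^{k'}$ for some $i\neq i'$. There are at most $R-1$ such sites $p'$ in $J$, since each of its intervals contains at most one site congruent to $p$ modulo $N^{k'}$. Each of them shares at most one coordinate, since $2^i-2^{i'}$ determines $(i,i')$. At least one coordinate of $L_p$ remains, and its coefficient is $c_p\neq0$.
\end{proof}

\subsection{Exponential mixing}

\begin{proof}[Proof of Theorem~\ref{thm:symbolic}\textup{(ii)} and \textup{(iii)}]
Given $m$, take the least $k\geq1$ with $N^k\geq2m$. Then $N^k\leq2Nm$, and Proposition~\ref{prop:windows} gives (ii) with $C_R:=6\cdot4^RN$.

For (iii), we may assume that $\Delta:=\Delta(\mathbf n)\geq4C_R+4$. Put $l:=\lfloor\Delta/(4C_R+4)\rfloor$. Each $f_i$ is uniformly within $\theta^l\|f_i\|_\theta$ of a function of $x[-l,l]$ bounded by $\|f_i\|_\infty$. The windows $[n_i-l,n_i+l]$ are at distance at least $\Delta-2l>C_R(2l+1)$, so the shifted approximations are independent by (ii). The left side of \eqref{eq:mixing} is therefore at most $2R\theta^l\prod_i\|f_i\|_\theta$.
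\end{proof}

Taking all but two of the functions equal to one, at remote times, we see that $(\sigma,\nu)$ satisfies \eqref{eq:two}. In particular $\nu$ is ergodic, and Theorem~\ref{thm:moments} applies to it.

\section{Failure of the CLT and of exponential mixing of order $R+1$}\label{sec:failure}

For $\mathbf j=(j_1<\dots<j_q)$, put $\Gamma(\mathbf j):=\nu(\prod_ig(z_{j_i}))$. By Lemma~\ref{lem:correlation}, $\Gamma\geq0$.

\begin{proposition}\label{prop:key}
There is $c>0$ such that, for all large $n$,
\[
\sum_{\substack{0\leq j_1<\dots<j_q<n\\ \Delta(\mathbf j)\geq cn}}\Gamma(\mathbf j)\geq cn^{q/2}.
\]
\end{proposition}
\begin{proof}
Choose $k\geq2$ with $4ql_k\leq n<4qNl_k$. By Lemma~\ref{lem:geometry}(iv), the expected number of level-$k$ markers in $[0,2ql_k)$ is at least $q/N$. Their cells are disjoint and lie in $[0,n)$. Each cell provides at least $(l_k/2)^q$ tuples with one site in each arm, and these tuples have $\Delta(\mathbf j)\geq l_k/2$. Apply Lemma~\ref{lem:correlation} and average over $\omega$. The sum of $\Gamma$ over the tuples in $[0,n)$ with $\Delta(\mathbf j)\geq l_k/2$ is at least
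\[
(q/N)\,(l_k/2)^q\,c_0^q(2l_k)^{-q/2}.
\]
Since $l_k>n/(4qN)$, the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:symbolic}\textup{(iv)} and \textup{(v)}]
The sum in Proposition~\ref{prop:key} has at most $n^q$ terms. One of them is at least $cn^{-q/2}$, which proves (v).

Let $S_n'$ be a sum of $n$ independent copies of $g(z_0)$. Any $q-1$ distinct spins are independent, so $\nu((S_ng)^2)=Rn$. For the same reason, the terms with a repeated index agree in the $q$-th moments of $S_ng$ and $S_n'$. Hence
\[
\nu\bigl((S_ng)^q\bigr)-\E\bigl[(S_n')^q\bigr]=q!\sum_{0\leq j_1<\dots<j_q<n}\Gamma(\mathbf j)\geq cn^{q/2}
\]
for all large $n$. The $q$-th moment of $S_n'/\sqrt n$ tends to that of $\mathcal N(0,R)$.

Suppose that a subsequence of $S_ng/\sqrt n$ had a Gaussian limit. By Theorem~\ref{thm:moments}, all moments would converge along it. The limit would be $\mathcal N(0,R)$, and yet its $q$-th moment would exceed that of $\mathcal N(0,R)$ by at least $c$. This contradiction proves (iv).
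\end{proof}

\section{Uniqueness of the measure of maximal entropy}\label{sec:entropy}

Put $h_*:=\log N+2\log q$. Let $[x]_n$ be the cylinder of $x$ on $[0,n)$, and let $b_{k,n}(x)$ be the number of sites in $[0,n)$ of level greater than $k$. The number of cells does not appear in the following estimate. This is the purpose of the constraints \eqref{eq:dummy}.

\begin{lemma}\label{lem:words}
For every $k\geq1$, uniformly in $x\in X^{(k)}$ and $n\geq1$,
\[
-\log\nu^{(k)}([x]_n)=nh_*+b_{k,n}(x)\log q+O_k(1).
\]
\end{lemma}
\begin{proof}
Condition first on the environment $\omega$ of $x$. Let $m$ be the number of markers of level at most $k$ in $[0,n)$, and put $b:=b_{k,n}(x)$. Moving the endpoints of $[0,n)$ by $O_k(1)$, inwards or outwards, we obtain intervals that cut no cell of level at most $k$. Each of them contains $m+O_k(1)$ such cells. The word $z[0,n)$ therefore has probability $q^{-n+m+O_k(1)}$.

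Exactly $m+b$ of the symbols $y_p$, $0\leq p<n$, are sampled freely. The others are determined by $\xi[0,n+4^RN^k)$. The word $(\xi,y)[0,n)$ therefore has probability $q^{-n-m-b+O_k(1)}$. The product of the two probabilities is $q^{-2n-b+O_k(1)}$.

Now let $\omega'$ agree with $\omega$ on $[0,n)$. This changes $b$ by $O_k(1)$, so the conditional probability of $[x]_n$ given $\omega'$ is zero or $q^{-2n-b+O_k(1)}$. If $\omega'$ agrees with $\omega$ on $[0,n)^{+N^k}$, the conditional probability is the same as for $\omega$. Both sets of environments have probability $N^{-n+O_k(1)}$, and the lemma follows.
\end{proof}

For invariant measures $\eta$ and $\eta'$, let $\mathcal D_n(\eta\|\eta')$ be the relative entropy of their marginals on $[0,n)$. If $\eta$ is carried by $X^{(k)}$ and has entropy $h(\eta)$, then Lemma~\ref{lem:words} gives
\begin{equation}\label{eq:relative}
0\leq s_k(\eta):=\lim_{n\to\infty}\tfrac1n\mathcal D_n(\eta\|\nu^{(k)})=h_*-h(\eta)+\eta(k(0)>k)\log q .
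\end{equation}
The last step below is the standard bounded relative entropy argument for uniqueness; compare~\cite{Bowen}.

\begin{proof}[Proof of Theorem~\ref{thm:symbolic}\textup{(i)}]
Taking $\eta=\nu^{(k)}$ in \eqref{eq:relative} gives $h(\nu^{(k)})\geq h_*$. By Proposition~\ref{prop:windows}(ii), $\nu^{(k)}$ converges weakly to $\nu$. Upper semicontinuity of entropy on $\mathsf A^\Z$ gives $h(\nu)\geq h_*$. By ergodic decomposition, it remains to show that every ergodic measure $\eta$ on $X$ with $h(\eta)\geq h_*$ equals $\nu$.

\step{1}{We have $s_k(\eta)=N^{-k-1}\log q$.}
If $\eta(k(0)=\infty)>0$, then ergodicity forces $\omega\equiv0$ almost surely. This would give $h(\eta)\leq3\log q<h_*$. Hence $\eta(k(0)>k)\to0$, and \eqref{eq:relative} shows that $h(\eta)=h_*$ and $s_k(\eta)\to0$.

Relative entropy decreases under projection to the environment. The $\omega$-marginal of $\eta$ thus has entropy at least $\log N-s_k(\eta)$ for every $k$, so it is the uniform Bernoulli measure. Therefore $\eta(k(0)>k)=N^{-k-1}$, as required.

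\step{2}{We have $\eta=\nu$.}
Put $m:=\lfloor N^k/2\rfloor$ and $Q:=4^{R+1}N^k$. By Proposition~\ref{prop:windows}, the words on the intervals $[jQ,jQ+m)$, $j\geq0$, are independent under $\nu^{(k)}$, and each has law $\nu|_{[0,m)}$. Relative entropy with respect to a product measure is superadditive, so
\[
n\,\mathcal D_m(\eta\|\nu)\leq\mathcal D_{nQ}(\eta\|\nu^{(k)})\quad\text{for every }n\geq1 .
\]
Dividing by $n$ and using Step~1, we obtain
\[
\mathcal D_m(\eta\|\nu)\leq Qs_k(\eta)\leq4^{R+1}\log q .
\]
This bound does not depend on $k$, while $m\to\infty$ with $k$.

Suppose that $\eta\neq\nu$. Both measures are ergodic, so word frequencies give events $E_m$, depending only on $x[0,m)$, with $\eta(E_m)\to1$ and $\nu(E_m)\to0$. Then
\[
\mathcal D_m(\eta\|\nu)\geq-\eta(E_m)\log\nu(E_m)-\log2\longrightarrow\infty,
\]
a contradiction. This completes the proof of Theorem~\ref{thm:symbolic}.
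\end{proof}

\begin{thebibliography}{99}
\bibitem{AF} R.~Aimino and J.~M.~Freitas, \emph{Large deviations for dynamical systems with stretched exponential decay of correlations}, arXiv:1812.09742.
\bibitem{BaP} L.~Barreira and Ya.~Pesin, \emph{Nonuniform hyperbolicity}, Encyclopedia Math. Appl. 115, Cambridge University Press, 2007.
\bibitem{BC} B.~Bassols Cornudella and M.~M.~Castro, \emph{Finite-order exponential mixing does not imply the central limit theorem}, arXiv preprint, October 2026.
\bibitem{Bil} P.~Billingsley, \emph{Convergence of probability measures}, first edition, Wiley, 1968.
\bibitem{BG} M.~Bj\"orklund and A.~Gorodnik, \emph{Central limit theorems for group actions which are exponentially mixing of all orders}, J. Anal. Math. 141 (2020), 457--482.
\bibitem{Bowen} R.~Bowen, \emph{Some systems with unique equilibrium states}, Math. Systems Theory 8 (1974/75), 193--202.
\bibitem{BP09} R.~C.~Bradley and A.~R.~Pruss, \emph{A strictly stationary, $N$-tuplewise independent counterexample to the central limit theorem}, Stochastic Process. Appl. 119 (2009), 3300--3318.
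\bibitem{BCS} J.~Buzzi, S.~Crovisier and O.~Sarig, \emph{Strong positive recurrence and exponential mixing for diffeomorphisms}, arXiv preprint, 2025.
\bibitem{Denker} M.~Denker, \emph{Uniform integrability and the central limit theorem for strongly mixing processes}, in Dependence in probability and statistics, Birkh\"auser, 1986.
\bibitem{DDKN} D.~Dolgopyat, C.~Dong, A.~Kanigowski and P.~N\'andori, \emph{Flexibility of statistical properties for smooth systems satisfying the central limit theorem}, Invent. Math. 230 (2022), 31--120.
\bibitem{DKRH} D.~Dolgopyat, A.~Kanigowski and F.~Rodriguez Hertz, \emph{Exponential mixing implies Bernoulli}, Ann. of Math. 199 (2024), 1225--1292; arXiv:2106.03147.
\bibitem{vDK} H.~von Dreifus and A.~Klein, \emph{A new proof of localization in the Anderson tight binding model}, Comm. Math. Phys. 124 (1989), 285--299.
\bibitem{Gordin} M.~I.~Gordin, \emph{The central limit theorem for stationary processes}, Dokl. Akad. Nauk SSSR 188 (1969), 739--741.
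\bibitem{HJ} J.~Hoffmann-J\o rgensen, \emph{Sums of independent Banach space valued random variables}, Studia Math. 52 (1974), 159--186.
\bibitem{KH} A.~Katok and B.~Hasselblatt, \emph{Introduction to the modern theory of dynamical systems}, Cambridge University Press, 1995.
\bibitem{Liverani} C.~Liverani, \emph{Central limit theorem for deterministic systems}, in International Conference on Dynamical Systems (Montevideo, 1995), Longman, 1996, 56--75.
\bibitem{Mal} A.~Maldonado, \emph{Exponentially mixing SRB measures are Bernoulli}, arXiv:2504.04044.
\bibitem{OpenAI} OpenAI, \emph{Rokhlin's multiple-mixing problem for one transformation}, preprint, 2026.
\bibitem{PS} C.~Pugh and M.~Shub, \emph{Ergodic attractors}, Trans. Amer. Math. Soc. 312 (1989), 1--54.
\bibitem{Young} L.-S.~Young, \emph{Statistical properties of dynamical systems with some hyperbolicity}, Ann. of Math. 147 (1998), 585--650.
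\end{thebibliography}

\end{document}
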